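\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\Ann}{Ann}

\title{The Fr\"oberg conjecture below the first Koszul relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Fr\"oberg conjecture for generic forms of degrees $d_1\le\dots\le d_r$ in all degrees less than $d_1+d_2$, in any number of variables and over any infinite field. For forms of one degree $d$, this gives the conjecture up to degree $2d-1$, and in all degrees when there are at least $2^{n-1}$ forms in $n$ variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $R=k[x_1,\dots,x_n]$, where $k$ is an infinite field, and put $N_j=\dim_k R_j$, so that $N_j=0$ for $j<0$. Consider an ideal $I$ generated by generic forms of positive degrees $d_1\le\dots\le d_r$. The Fr\"oberg conjecture \cite{Froberg} predicts that $R/I$ has Hilbert series
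\begin{equation}\label{eq:froberg}
\left[\frac{\prod_{i=1}^r(1-t^{d_i})}{(1-t)^n}\right],
\end{equation}
where the brackets replace the first non-positive coefficient, and all later ones, by zero.

The prediction is known to be correct for $r\le n$, for $n=2$ \cite{Froberg}, for $n=3$ \cite{Anick}, and, in characteristic zero, for $r=n+1$ \cite{Stanley,Watanabe}.

Another line of work fixes a coefficient of the series. For forms of one degree $d$, Hochster and Laksov \cite{HL} settled degree $d+1$. Boij, Dannetun and Lundqvist \cite{BDL} recently settled degree $d+2$ for $d>2$, and all degrees up to $2d-1$ when $n$ is sufficiently large in terms of $d$. Further ranges of the parameters are treated in \cite{Aubry,MM,Nenashev,BC}.

The first Koszul relation among the generators has degree $d_1+d_2$. Below this degree, the conjecture says that the monomial multiples of the generators are linearly independent or span all forms. Our main result establishes this in the whole range.

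\begin{theorem}\label{thm:main}
Let $k$ be an infinite field, and let $I\subseteq k[x_1,\dots,x_n]$ be generated by $r\ge2$ generic forms of degrees $d_1\le\dots\le d_r$. Then
\[
\dim_k(R/I)_j=\max\Bigl(N_j-\sum_{i=1}^rN_{j-d_i},\,0\Bigr)\qquad\text{for all } j<d_1+d_2,
\]
and the Fr\"oberg conjecture is true up to degree $d_1+d_2-1$. In particular, for forms of degree $d$ it is true up to degree $2d-1$, for all $n$, $d$ and $r$.
\end{theorem}

When the series \eqref{eq:froberg} reaches zero in this range, we obtain the entire Hilbert series.

\begin{corollary}\label{cor:many}
The Fr\"oberg conjecture is true in all degrees if $\sum_iN_{j-d_i}\ge N_j$ for some $0\le j<d_1+d_2$. For $r$ forms of degree $d$, this is the case when
\[
r\ge\prod_{i=1}^{n-1}\frac{2d-1+i}{d-1+i},
\]
and hence, for every $d$, when $r\ge2^{n-1}$.
\end{corollary}

Theorem \ref{thm:main} rests on a dimension bound for catalecticant rank loci. For $\lambda\in R_j^*$, let $h_e(\lambda)$ be the rank of the bilinear form $(u,v)\mapsto\lambda(uv)$ on $R_e\times R_{j-e}$. For an irreducible variety $X\subseteq R_j^*$, let $h_e(X)$ be the maximum of $h_e$ on $X$, which is also its value at a general point.

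\begin{theorem}\label{thm:cat}
Let $k$ be algebraically closed and let $0\le 2e<j$. Every irreducible variety $X\subseteq R_j^*$ satisfies
\[
\frac{\dim X}{N_j}\le\frac{h_e(X)}{N_e}.
\]
\end{theorem}

In Section \ref{sec:count} we reduce Theorem \ref{thm:main} to bounds of this type. Section \ref{sec:hyperplane} collects what we need about general hyperplanes and conormal spaces. In Section \ref{sec:products} we prove an inequality of Brunn--Minkowski type for the product of two spaces of forms, and in Section \ref{sec:cat} we use it to prove Theorem \ref{thm:cat}. This already settles the case of equal degrees, and the general case is completed in Section \ref{sec:mixed}. In Section \ref{sec:discussions} we compare with earlier results and describe what remains open.

\section{The Hochster--Laksov count on the dual side}\label{sec:count}

The dimension of $I_j$ is the rank of a matrix whose entries are coefficients of the generators. Maximal rank is an open condition, and a non-zero polynomial does not vanish identically on the points of an infinite field. It is therefore enough to find one example over the algebraic closure, and from now on $k$ is algebraically closed. Both theorems are immediate for $n=1$, so we assume $n\ge2$ unless otherwise stated, and we write $m=n-1$. Varieties are locally closed subsets of vector spaces.

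For $\lambda\in R_j^*$ and $g\in R_c$, define $g\circ\lambda\in R_{j-c}^*$ by $(g\circ\lambda)(u)=\lambda(gu)$. The forms $g$ with $g\circ\lambda=0$ span a homogeneous ideal $\Ann\lambda$, and $(\Ann\lambda)_e$ has codimension $h_e(\lambda)$ in $R_e$. We have
\[
h_e(\lambda)=h_{j-e}(\lambda),\qquad \Ann(g\circ\lambda)=(\Ann\lambda):g,\qquad h_e(g\circ\lambda)\le h_e(\lambda),
\]
with the convention that $h_e=0$ for $e<0$ and for $e>j$. By a \emph{rank stratification} of a linear subspace of $R_j^*$ we mean a finite cover by irreducible varieties on each of which all the functions $h_e$ are constant. Such covers exist since rank conditions are locally closed.

Hochster and Laksov \cite{HL} estimate the dimension of the variety of pairs consisting of a tuple of forms and a syzygy. We replace the syzygy by a functional that vanishes on the ideal.

\begin{lemma}\label{lemma:incidence}
Let $X\subseteq R_j^*$ be an irreducible variety on which all $h_e$ are constant. For general forms $f_1,\dots,f_r$ of degrees $d_1,\dots,d_r$, the set $X\cap(f_1,\dots,f_r)_j^\perp$ is empty or has dimension at most $\dim X-\sum_ih_{j-d_i}(X)$.
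\end{lemma}

\begin{proof}
Let $F=\prod_iR_{d_i}$. For fixed $\lambda\in X$, the equations $f_i\circ\lambda=0$ define a linear subspace of $F$ of codimension $\sum_ih_{j-d_i}(X)$. The variety of all solutions $(f_1,\dots,f_r,\lambda)$ thus has dimension $\dim F+\dim X-\sum_ih_{j-d_i}(X)$. Now apply the fiber dimension theorem to its projection to $F$.
\end{proof}

\begin{lemma}\label{lemma:criterion}
Let $L\subseteq R_j^*$ be a non-zero linear subspace. Suppose that every irreducible variety $X\subseteq L$ satisfies
\[
\frac{\dim X}{\dim L}\le\frac{h_{j-d_i}(X)}{N_{j-d_i}}\qquad\text{for all $i$ with } d_i\le j.
\]
Then, for general forms $f_i$ of degrees $d_i$,
\[
\dim\bigl(L\cap(f_1,\dots,f_r)_j^\perp\bigr)=\max\Bigl(\dim L-\sum_iN_{j-d_i},\,0\Bigr).
\]
\end{lemma}

\begin{proof}
The left side is at least the right side for any forms. For the converse, apply Lemma \ref{lemma:incidence} to each member $X$ of a rank stratification of $L$. By assumption,
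\[
\dim X-\sum_ih_{j-d_i}(X)\le\frac{\dim X}{\dim L}\Bigl(\dim L-\sum_iN_{j-d_i}\Bigr),
\]
and $0\le\dim X/\dim L\le1$.
\end{proof}

\section{Restriction to a general hyperplane}\label{sec:hyperplane}

In this section $S$ is either $R$ or $R/(f)$, for a non-zero form $f$ of positive degree. If $S_j\ne0$, the \emph{density} of a subspace $U\subseteq S_j$ is
\[
\delta(U)=\frac{\dim U}{\dim S_j}.
\]
For $g\in R_c$ we put $U:g=\{u\in S_{j-c}\mid gu\in U\}$. For a linear form $\ell$, we write $U_\ell$ for the image of $U$ in $(S/\ell S)_j$. The densities of these spaces are taken in $S_{j-c}$ and $(S/\ell S)_j$, respectively. If $\ell$ is a non-zero-divisor on $S$, then
\begin{equation}\label{eq:additive}
\dim U=\dim U_\ell+\dim(U:\ell),
\end{equation}
and the same holds for codimensions. For $S=R$ and $j\ge1$, this reads
\begin{equation}\label{eq:pascal}
(j+m)\,\delta(U)=m\,\delta(U_\ell)+j\,\delta(U:\ell).
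\end{equation}

For $S=R$, the next lemma is a weak form of Green's hyperplane restriction theorem \cite{Green}; see \cite{Greco} for scaled versions of that theorem. We also need the case $S=R/(f)$, so we give a proof, using Green's device of two general hyperplanes.

\begin{lemma}\label{lemma:green}
Let $n\ge1$ and $j\ge1$, suppose that $S_j\ne0$, and let $U\subseteq S_j$ be a subspace. For a general linear form $\ell$ we have $\delta(U:\ell)\le\delta(U)$. If $(S/\ell S)_j\ne0$, then also $\delta(U)\le\delta(U_\ell)$.
\end{lemma}

\begin{proof}
We use induction on $n+j$. If $n=1$, multiplication by $\ell$ is an isomorphism $S_{j-1}\to S_j$, and we are done. If $n\ge2$, a general $\ell$ is a non-zero-divisor, and $S/\ell S$ is a ring of the same kind in $n-1$ variables. When $(S/\ell S)_j=0$, multiplication by $\ell$ is again an isomorphism.

Otherwise \eqref{eq:additive} shows that $\delta(U)$ is a weighted mean of $\delta(U:\ell)$ and $\delta(U_\ell)$, so it is enough to prove $\delta(U:\ell)\le\delta(U_\ell)$. For a general pair $(\ell,\ell')$ of linear forms,
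\[
\delta(U:\ell)\le\delta\bigl((U:\ell)_{\ell'}\bigr)\le\delta(U_{\ell'}:\ell)\le\delta(U_{\ell'})=\delta(U_\ell).
\]
The first inequality is the induction hypothesis in degree $j-1$, and is an equality if $j=1$. The second comes from an inclusion, and the third is the induction hypothesis for $S/\ell'S$. The first and third are constructible conditions on $(\ell,\ell')$ which hold on a dense subset of a general fiber of one of the two projections, so both hold for a general pair.
\end{proof}

For a smooth point $\lambda$ of an irreducible variety $X\subseteq R_j^*$, the \emph{conormal space} is $C=(T_\lambda X)^\perp\subseteq R_j$. Its codimension is $\dim X$. Part b) below is the usual description of tangent spaces to catalecticant loci; see \cite{IK}.

\begin{lemma}\label{lemma:conormal}
Let $X$, $\lambda$ and $C$ be as above. Let $g\in R_c$ with $c\le j$, and let $X'$ be the closure of $g\circ X$ in $R_{j-c}^*$.
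\begin{enumerate}[label=\alph*)]
\item The codimension of $C:g$ in $R_{j-c}$ is at most $\dim X'$.
\item If $h_e(g\circ\lambda)=h_e(X')$, then $\Ann(g\circ\lambda)_e\cdot\Ann(g\circ\lambda)_{j-c-e}\subseteq C:g$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $C:g=(g\circ T_\lambda X)^\perp$, and $g\circ T_\lambda X$ is the image of the differential of $X\to X'$ at $\lambda$. The rank of the differential at a smooth point is at most its rank at a general point, which is at most $\dim X'$. This proves a).

For b), put $t=h_e(X')$. A tangent vector to the variety of bilinear forms of rank at most $t$, at a form of rank exactly $t$, vanishes on the product of the left and right kernels. Apply this to the bilinear form on $R_e\times R_{j-c-e}$ defined by $g\circ\lambda$ and to the tangent vectors in $g\circ T_\lambda X$.
\end{proof}

We identify $S_j^*$ with a subspace of $R_j^*$.

\begin{lemma}\label{lemma:descent}
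Let $j\ge1$ and let $X\subseteq S_j^*$ be an irreducible variety. For a general linear form $\ell$, the closure $X'\subseteq S_{j-1}^*$ of $\ell\circ X$ satisfies
\[
\frac{\dim X}{\dim S_j}\le\frac{\dim X'}{\dim S_{j-1}}\qquad\text{and}\qquad h_e(X')\le h_e(X)\ \text{ for all } e.
\]
\end{lemma}

\begin{proof}
The conormal space at a smooth point of $X$ contains the kernel of $R_j\to S_j$. Apply Lemma \ref{lemma:green} to its image in $S_j$, and then use Lemma \ref{lemma:conormal}a. The second assertion follows from $h_e(\ell\circ\lambda)\le h_e(\lambda)$.
\end{proof}

\section{Products of spaces of forms}\label{sec:products}

By Lemma \ref{lemma:conormal}, conormal spaces contain products of spaces of forms, so we need a lower bound for the dimension of such a product. For powers of a single space, this problem has been studied by Boij and Conca \cite{BoijConca}. The bound below is modeled on the Brunn--Minkowski inequality and on its proof by slicing; see \cite{Gardner}. We write $UV$ for the span of all products $uv$ with $u\in U$ and $v\in V$.

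\begin{theorem}\label{thm:product}
Let $U\subseteq R_e$ and $V\subseteq R_d$ be subspaces with $U\ne0$, and put $a=e+m$. Then
\[
\delta(UV)\ge\delta(V)\left(\frac{d+a\,\delta(U)^{1/m}}{d+a}\right)^{m}\ge\delta(V)\,\delta(U)^{a/(d+a)}.
\]
\end{theorem}

The second inequality is the weighted inequality of arithmetic and geometric means. We prove the first by induction, and the induction step is the following numerical statement.

\begin{lemma}\label{lemma:numerical}
Let $m\ge2$ and $d,e\ge1$ be integers, and put $p=m-1$, $a=e+m$ and $J=d+a$. Suppose that
\[
0\le\sigma_1\le\sigma\le\sigma_0\le1,\qquad \sigma>a^{-m},\qquad a\sigma=m\sigma_0+e\sigma_1 .
\]
Define
\begin{align*}
G&=\frac{d+a\sigma^{1/m}}{J}, & G_0&=\frac{d+(a-1)\sigma_0^{1/p}}{J-1},\\
G_1&=\frac{d+(a-1)\sigma_1^{1/m}}{J-1}, & G_2&=\frac{d-1+a\sigma^{1/m}}{J-1},
\end{align*}
except that $G_1=0$ if $\sigma_1=0$. Then, for every $\rho\in[0,1]$,
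\begin{equation}\label{eq:step}
JG^m\le\bigl(m+d(1-\rho)\bigr)G_0^p+(d+e)\max\bigl(G_1^m,\ \rho\,G_2^m\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $x=\sigma^{1/m}$, $x_0=\sigma_0^{1/p}$ and $b=(ax-1)/(a-1)$. Then $0<b\le x$ and
\[
G_2=\frac{d+(a-1)b}{J-1}.
\]
Let $s_1=b^m$, and define $s_0$ by $a\sigma=ms_0+es_1$. Thus $(s_0,s_1)$ is the value of $(\sigma_0,\sigma_1)$ at which $G_1=G_2$.

\smallskip
\emph{Step 1.} We show that $s_0\ge b^p$ and that
\begin{equation}\label{eq:balance}
JG^m-(d+e)G_2^m\le m\left(\frac{d+(a-1)s_0^{1/p}}{J-1}\right)^{p}.
\end{equation}
Put $h=a(1-x)$, so that $1-G_2=h/(J-1)$. Let $Z_d$ be a random variable which is $0$ with probability $G_2$ and is otherwise uniformly distributed on $[0,h/J]$. Since $d+e=J-m$ and $G=G_2+(1-G_2)/J$, we get
\begin{align*}
\frac{JG^m-(d+e)G_2^m}{m}
&=G_2^m+(1-G_2)\int_0^1\Bigl(G_2+u\,\frac{1-G_2}{J}\Bigr)^{p}du\\
&=\mathbb E\left[\left(\frac{d+(a-1)b+Z_d}{J-1}\right)^{p}\right].
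\end{align*}
This computation is also valid for $d=0$, with $J=a$, and then the left side equals $s_0$. In terms of $L^p$-norms,
\[
\|(a-1)b+Z_0\|_p=(a-1)s_0^{1/p},
\]
and in particular $s_0\ge b^p$. For $z\ge0$, the probability that $Z_d>z$ is $\max(h-Jz,0)/(J-1)$, which is non-increasing in $d$. Together with Minkowski's inequality, this gives
\[
\|d+(a-1)b+Z_d\|_p\le d+\|(a-1)b+Z_0\|_p=d+(a-1)s_0^{1/p},
\]
and \eqref{eq:balance} follows.

\smallskip
\emph{Step 2. The case $\sigma_1\ge s_1$.} It suffices to prove
\begin{equation}\label{eq:caseone}
JG^m\le mG_0^p+(d+e)G_1^m.
\end{equation}
Fix $\sigma$ and let $\sigma_1$ vary in $[s_1,\sigma]$, with $\sigma_0=(a\sigma-e\sigma_1)/m$. The function $s\mapsto(A+Bs^{1/q})^q$ is concave for $A,B\ge0$ and $q\ge1$. Hence the right side of \eqref{eq:caseone} is concave in $\sigma_1$, and we only have to check the two endpoints.

At $\sigma_1=s_1$, the inequality is \eqref{eq:balance}. At $\sigma_1=\sigma$ we have $\sigma_0=\sigma$, so $G_0^p\ge G_1^m$ by the power mean inequality. Moreover,
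\[
G_1=1-\frac{a-1}{J-1}(1-x)\ge1-\frac aJ(1-x)=G.
\]
Since $m+d+e=J$, this proves \eqref{eq:caseone}.

\smallskip
\emph{Step 3. The case $\sigma_1<s_1$.} Now $G_1<G_2$ and $\sigma_0>s_0\ge b^p$, so $x_0>b$. Put $\theta=\max\bigl(\rho,(G_1/G_2)^m\bigr)\in[0,1]$. It suffices to prove
\begin{equation}\label{eq:casetwo}
JG^m-\theta(d+e)G_2^m\le\bigl(m+d(1-\theta)\bigr)G_0^p.
\end{equation}
The left side is affine in $\theta$, and we estimate its values at $1$ and at $0$. Let
\[
\kappa=\frac{(a-1)x_0}{d+(a-1)x_0}.
\]
By \eqref{eq:balance} and the convexity of the $p$-th power,
\begin{equation}\label{eq:atone}
\begin{aligned}
JG^m-(d+e)G_2^m&\le mG_0^p\Bigl(1-\kappa+\kappa\,\frac{s_0^{1/p}}{x_0}\Bigr)^{p}
\le mG_0^p\Bigl(1-\kappa+\kappa\,\frac{s_0}{\sigma_0}\Bigr)\\
&=G_0^p\Bigl(m-\frac{e}{\sigma_0}\,\kappa(s_1-\sigma_1)\Bigr).
\end{aligned}
\end{equation}
On the other hand, H\"older's inequality gives
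\[
(d+ax)^m\le(d+ax_0)^p\Bigl(d+\frac{ax^m}{x_0^p}\Bigr),
\]
and $(d+ax_0)/J\le G_0$ because $x_0\le1$. Therefore
\begin{equation}\label{eq:atzero}
JG^m\le G_0^p\Bigl(d+\frac{a\sigma}{\sigma_0}\Bigr)=G_0^p\Bigl(m+d+\frac{e}{\sigma_0}\,\sigma_1\Bigr).
\end{equation}
Adding $\theta$ times \eqref{eq:atone} and $1-\theta$ times \eqref{eq:atzero}, we obtain \eqref{eq:casetwo} provided that
\begin{equation}\label{eq:odds}
(1-\theta)\sigma_1\le\theta\kappa(s_1-\sigma_1).
\end{equation}

This is clear if $\sigma_1=0$. Otherwise, put $\kappa'=(a-1)b/(d+(a-1)b)$, and note that $\kappa'\le\kappa$. By the convexity of $y\mapsto y^{-m}$,
\[
\frac1\theta\le\Bigl(\frac{G_1}{G_2}\Bigr)^{-m}
=\Bigl(1-\kappa'+\kappa'\Bigl(\frac{\sigma_1}{s_1}\Bigr)^{1/m}\Bigr)^{-m}
\le1-\kappa'+\kappa'\,\frac{s_1}{\sigma_1}
\le1+\kappa\,\frac{s_1-\sigma_1}{\sigma_1},
\]
which is \eqref{eq:odds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
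We may assume $V\ne0$, and we use induction on $m+d+e$. If $d=0$ or $e=0$, the first inequality is an equality. If $m=1$, comparing leading monomials gives $\dim UV\ge\dim U+\dim V-1$. This suffices, since
\[
\dim U+\dim V-1-\frac{\dim V}{d+1}(d+\dim U)=(\dim U-1)\Bigl(1-\frac{\dim V}{d+1}\Bigr)\ge0.
\]

Now let $m\ge2$ and $d,e\ge1$. For a general linear form $\ell$, put
\[
\sigma=\delta(U),\qquad\sigma_0=\delta(U_\ell),\qquad\sigma_1=\delta(U:\ell),\qquad\rho=\frac{\delta(V:\ell)}{\delta(V)}.
\]
We have $\sigma\ge\binom am^{-1}>a^{-m}$, and the other hypotheses of Lemma \ref{lemma:numerical} hold by Lemma \ref{lemma:green} and \eqref{eq:pascal}. Also by \eqref{eq:pascal},
\[
m\,\delta(V_\ell)=\bigl(m+d(1-\rho)\bigr)\delta(V).
\]
In the notation of Lemma \ref{lemma:numerical}, the induction hypothesis gives
\[
\delta(U_\ell V_\ell)\ge\delta(V_\ell)G_0^p,\qquad
\delta\bigl((U:\ell)V\bigr)\ge\delta(V)G_1^m,\qquad
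\delta\bigl(U(V:\ell)\bigr)\ge\rho\,\delta(V)G_2^m,
\]
where the middle inequality is trivial if $U:\ell=0$.

We have $(UV)_\ell=U_\ell V_\ell$, and $(UV):\ell$ contains both $(U:\ell)V$ and $U(V:\ell)$. Applying \eqref{eq:pascal} to $UV$, we see that $J\,\delta(UV)$ is at least $\delta(V)$ times the right side of \eqref{eq:step}. Hence $\delta(UV)\ge\delta(V)G^m$.
\end{proof}

\section{Catalecticant rank loci}\label{sec:cat}

The essential case of Theorem \ref{thm:cat} is $j=2e+1$. We pass from $e$ to $e-1$ by cutting the conormal space with two general hyperplanes. Each cut leaves a trace which contains a product of spaces of forms, and we bound a weighted mean of the densities of the two traces.

\begin{proof}[Proof of Theorem \ref{thm:cat}]
If $e=0$, then either $X=\{0\}$ or $h_0(X)=1$, and there is nothing to prove. We assume $e\ge1$ and use induction on $j$. If $j>2e+1$, the claim follows from Lemma \ref{lemma:descent} with $S=R$ and the induction hypothesis. So let $j=2e+1$.

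\smallskip
\emph{Step 1. The choice of a point and two hyperplanes.} Let $t$, $t_1$ and $t_2$ be the maxima of
\[
h_e(\lambda),\qquad h_e(\ell\circ\lambda),\qquad h_{e-1}(\ell\ell'\circ\lambda)
\]
for $(\lambda,\ell,\ell')\in X\times R_1\times R_1$. All three are attained on a dense open set. Choose a smooth point $\lambda$ in the projection of this set to $X$, and let $C\subseteq R_{2e+1}$ be the conormal space at $\lambda$. Then choose $\ell$ and, after that, $\ell'$ general. In this way the three maxima are attained at $(\lambda,\ell,\ell')$, and Lemma \ref{lemma:green} applies to $C:\ell$ and $\ell'$. Put
\[
\zeta_1=1-\delta(C_\ell),\qquad\zeta_2=1-\delta\bigl((C:\ell)_{\ell'}\bigr),\qquad\zeta_3=1-\delta(C:\ell\ell').
\]
Two applications of \eqref{eq:additive} give
\begin{equation}\label{eq:dimX}
\frac{\dim X}{N_{2e+1}}=\frac{m}{2e+1+m}\,\zeta_1+\frac{N_{2e}-N_{2e-1}}{N_{2e+1}}\,\zeta_2+\frac{N_{2e-1}}{N_{2e+1}}\,\zeta_3.
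\end{equation}
Moreover,
\begin{equation}\label{eq:lower}
\zeta_2\le\zeta_3\le\frac{t_2}{N_{e-1}}.
\end{equation}
Here the first inequality is Lemma \ref{lemma:green}. The second follows from Lemma \ref{lemma:conormal}a and the induction hypothesis, applied to the closure of $\ell\ell'\circ X$ in $R_{2e-1}^*$.

\smallskip
\emph{Step 2. The two traces.} Let $M=\dim(R/\ell R)_e=mN_e/(e+m)$, and put
\[
w=\frac{e+m}{2e+1+m},\qquad z=1-\frac{t-t_2}{M},\qquad q=\frac{t-t_1}{M}\ge0.
\]
We claim that
\begin{equation}\label{eq:traces}
w\zeta_1+(1-w)\zeta_2\le1-z.
\end{equation}
This is trivial if $z\le0$, so suppose that $z>0$.

Let $U=(\Ann\lambda)_e$, $V=(\Ann\lambda)_{e+1}$ and $W=V:\ell=\Ann(\ell\circ\lambda)_e$. By Lemma \ref{lemma:conormal}b, with $g=1$ and with $g=\ell$, we have $UV\subseteq C$ and $WW\subseteq C:\ell$. Hence
\begin{equation}\label{eq:inclusions}
U_\ell V_\ell\subseteq C_\ell\qquad\text{and}\qquad W_{\ell'}W_{\ell'}\subseteq(C:\ell)_{\ell'}.
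\end{equation}
Both $U$ and $V$ have codimension $t$, the space $W$ has codimension $t_1$, and $W:\ell'=\Ann(\ell\ell'\circ\lambda)_{e-1}$ has codimension $t_2$. Since $U:\ell\subseteq W:\ell'$, the codimension of $U:\ell$ is at least $t_2$. By \eqref{eq:additive}, the codimensions of $W_{\ell'}$ and $V_\ell$ are $t_1-t_2$ and $t-t_1$, and that of $U_\ell$ is at most $t-t_2$. In terms of densities,
\[
\delta(W_{\ell'})=z+q,\qquad\delta(U_\ell)\ge z,\qquad\delta(V_\ell)=1-\frac{e+1}{e+m}\,q.
\]
In particular $q<1$. Since $(e+1)/(e+m)=(1-w)/w\le1$, Bernoulli's inequality gives $\delta(V_\ell)^w\ge(1-q)^{1-w}$.

We now apply Theorem \ref{thm:product} to the products in \eqref{eq:inclusions}, which lie in polynomial rings in $m$ variables. With
\[
\alpha_1=\frac{e+m-1}{2e+m},\qquad\alpha_2=\frac{e+m-1}{2e+m-1},
\]
we obtain
\[
1-\zeta_1\ge\delta(V_\ell)\,z^{\alpha_1},\qquad1-\zeta_2\ge(z+q)^{1+\alpha_2}\ge(z+q)\,z^{\alpha_2}.
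\]
For $m=1$ these bounds are immediate, as a non-zero space of forms in one variable has density $1$. From $z+q\le1$ we get $(z+q)(1-q)\ge z$. The weighted inequality of arithmetic and geometric means therefore yields
\begin{align*}
w(1-\zeta_1)+(1-w)(1-\zeta_2)
&\ge\bigl((z+q)(1-q)\bigr)^{1-w}z^{w\alpha_1+(1-w)\alpha_2}\\
&\ge z^{1-w+w\alpha_1+(1-w)\alpha_2}.
\end{align*}
The last exponent is at most $1$. Indeed, $\alpha_2\le(e+m)/(2e+m)$, so
\[
\alpha_1+\frac{1-w}{w}\,\alpha_2\le\frac{e+m-1}{2e+m}+\frac{e+1}{2e+m}=1.
\]
As $0<z\le1$, this proves \eqref{eq:traces}.

\smallskip
\emph{Step 3. Comparison of weights.} Since $t=t_2+M(1-z)$, it follows from \eqref{eq:lower} and \eqref{eq:traces} that
\begin{equation}\label{eq:rank}
\frac{t}{N_e}\ge\frac{m}{2e+1+m}\,\zeta_1+\frac{m(1-w)}{e+m}\,\zeta_2+\frac{e}{e+m}\,\zeta_3.
\end{equation}
The right sides of \eqref{eq:dimX} and \eqref{eq:rank} are convex combinations of $\zeta_1,\zeta_2,\zeta_3$, with the same weight on $\zeta_1$. The weight on $\zeta_3$ is at least as large in \eqref{eq:rank}, because
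\[
\frac{e}{e+m}\ge\frac{2e(2e+1)}{(2e+m)(2e+1+m)}=\frac{N_{2e-1}}{N_{2e+1}}
\]
is equivalent to $m^2\ge m$. Since $\zeta_3\ge\zeta_2$, we conclude that $\dim X/N_{2e+1}\le t/N_e$.
\end{proof}

If $j<2d_1$, then $2(j-d_i)<j$ for all $i$. Theorem \ref{thm:cat} and Lemma \ref{lemma:criterion}, with $L=R_j^*$, thus prove the formula of Theorem \ref{thm:main} in these degrees. This covers the case of equal degrees.

\section{The case $2d_1\le j<d_1+d_2$}\label{sec:mixed}

In this range Theorem \ref{thm:cat} does not apply to the first generator. We deal with this by working modulo that generator.

\begin{prop}\label{prop:hypersurface}
Let $f$ be a general form of degree $d\ge1$, and let $S=R/(f)$. If $0\le e<d$ and $2e<j$, then every irreducible variety $Y\subseteq S_j^*$ satisfies
\[
\frac{\dim Y}{\dim S_j}\le\frac{h_e(Y)}{N_e}.
\]
\end{prop}

\begin{proof}
Fix a rank stratification of $R_j^*$ for each $j<2d$, and choose $f$ so that the conclusion of Lemma \ref{lemma:incidence}, with $r=1$, holds for all of their members.

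Suppose first that $j<2d$. Some stratum $X$ contains a dense subset of $Y$, and then $h_e(X)=h_e(Y)$. Since $2(j-d)<j$, Theorem \ref{thm:cat} gives $h_{j-d}(X)\ge N_{j-d}\dim X/N_j$, an inequality which is trivial when $j<d$. Hence
\[
\dim Y\le\dim X-h_{j-d}(X)\le\frac{\dim X}{N_j}\,(N_j-N_{j-d})\le\frac{h_e(Y)}{N_e}\,\dim S_j,
\]
where the last step uses Theorem \ref{thm:cat} again.

If $j\ge2d$, then $2e<j-1$, and the claim follows from Lemma \ref{lemma:descent} by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $0\le j<d_1+d_2$. Choose $f_1$ of degree $d_1$ as in Proposition \ref{prop:hypersurface}, and let $L=(f_1)_j^\perp$, which has dimension $N_j-N_{j-d_1}>0$. For $i\ge2$ we have $j-d_i<d_1\le d_i$, and so $2(j-d_i)<j$. By Proposition \ref{prop:hypersurface}, we may apply Lemma \ref{lemma:criterion} to $L$ and the degrees $d_2,\dots,d_r$. This gives an ideal $I$ for which $I_j^\perp$ has the stated dimension, and so the formula holds for generic forms.

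For $j<d_1+d_2$, the number $N_j-\sum_iN_{j-d_i}$ is the coefficient of $t^j$ in \eqref{eq:froberg} before truncation. If it is non-positive for some such $j$, then $R/I$ vanishes in degree $j$, and hence in all higher degrees. Thus the Hilbert series agrees with \eqref{eq:froberg} up to degree $d_1+d_2-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:many}]
Under the hypothesis, the Hilbert series and \eqref{eq:froberg} agree up to degree $j$, and both vanish from degree $j$ on. For forms of degree $d$, take $j=2d-1$. The product in the statement is $N_{2d-1}/N_{d-1}$, and each of its factors is at most $2$.
\end{proof}

\section{Discussions}\label{sec:discussions}

The closest earlier work is that of Boij, Dannetun and Lundqvist \cite{BDL}. For forms of degree $d$ and $d'<d$, they stratify the possible syzygies of degree $d'$ and apply Macaulay's theorem. That argument requires $N_{d+d'}\ge N_{d'}^2$. Under this condition they prove the conjecture up to degree $d+d'$ for $d'\le2100$, and they handle the remaining cases with $d'=2$ by computer. Theorem \ref{thm:main} contains these results, as well as their theorem for large $n$. It has no condition on $n$ or on $d'<d$, allows different degrees, and uses no computer calculation.

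For $d'<d$, Theorem \ref{thm:main} also contains the criteria of Aubry \cite{Aubry}, who needs $d$ to be large in terms of $n$ and $d'$, and of Migliore and Mir\'o-Roig \cite{MM}, who bound $r$ independently of $n$. Nenashev \cite{Nenashev} treats all $r$ at distance at least $N_{d'}$ from the critical value $N_{d+d'}/N_{d'}$. Blomenhofer and Casarotti \cite{BC} extend his method to different degrees, again with a gap around the critical case. Below degree $d_1+d_2$, these gaps are now closed.

The number $2^{n-1}$ in Corollary \ref{cor:many} also occurs in the theorem of Fr\"oberg, Ottaviani and Shapiro \cite{FOS} on sums of powers. For squares, their result says that $2^{n-1}$ general complex forms of degree $d$ generate all forms of degree $2d$. We obtain this in degree $2d-1$, together with the Hilbert function in all lower degrees.

As a consequence, for fixed $n$ and in characteristic zero, the conjecture for equal degrees can fail only if $n+2\le r<2^{n-1}$. In four variables this leaves $r=6$ and $r=7$. For six forms in four variables, Wang \cite{Wang} proves the conjecture for $d\le30$, and for large $d$ outside a narrow window of degrees. Those results reach beyond degree $2d$ and do not follow from ours.

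We have not proved the full conjecture. Outside Corollary \ref{cor:many}, we do not determine the Hilbert function in degree $d_1+d_2$, for instance in degree four for quadrics. The condition $2e<j$ in Theorem \ref{thm:cat} cannot be relaxed. For $n\ge2$ and $j=2e\ge2$, a component $X$ of the zero set of the catalecticant determinant has $\dim X\ge N_{2e}-1$ and $h_e(X)\le N_e-1$, which violates the bound. This reflects the Koszul relations, and an extension of the method to degree $2d$ would need a bound on the rank loci that takes them into account.

\end{document}
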